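\documentclass{amsart}

\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\Sk}{Sk}
\newcommand{\res}{\mathord{\upharpoonright}}

\begin{document}

\title[Complete accumulation points in normal spaces]{Complete accumulation points in \\ normal topological spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{$[\nu,\nu]$-compactness; complete accumulation point; linearly Lindel\"of space; Dowker space; countable extent; countably complete filter; exact upper bound}

\subjclass[2020]{54D20, 54D15, 54G20; 54A35, 03E04, 03E75}

\begin{abstract}
We construct in ZFC a normal space which is not countably paracompact and in which every set of uncountable regular cardinality other than $\aleph_2$ has a complete accumulation point. In particular, there is a Dowker space with countable extent. Cardinal arithmetic alone suffices to remove the exception: if some $\kappa=\aleph_{\alpha+\omega}$ is a strong limit with $2^\kappa=\kappa^+$, then there is a normal linearly Lindel\"of space which is not Lindel\"of. Hence the problem of Mi\v{s}\v{c}enko and Howes has a positive answer in every model of GCH and in every set forcing extension of such a model.
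\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In an ordered space, questions about complete accumulation points are largely questions about gaps. Given a class $H$ of infinite regular cardinals, Lipparini \cite{Lip} calls a space \emph{$H$-compact} if each subset with cardinality in $H$ has a complete accumulation point. When $H$ consists of the regular cardinals at which an ultrafilter $D$ is decomposable, he proves that, for generalized ordered (GO) spaces, $H$-compactness amounts both to $D$-compactness and to the absence of (pseudo-)gaps with type in $H$.

The oldest problem on $H$-compactness concerns the class of all uncountable regular cardinals, a case going back to Alexandroff and Urysohn \cite{AU}. Spaces which are $H$-compact for this class are called \emph{linearly Lindel\"of}. Lindel\"of spaces are linearly Lindel\"of. The converse holds for countably paracompact spaces, hence for GO spaces, but Mi\v{s}\v{c}enko \cite{Mi} showed that it fails for Tychonoff spaces. Further counterexamples are in \cite{AB,Ku,KL}. Mi\v{s}\v{c}enko and Howes \cite{Ho} asked whether there is a \emph{normal} counterexample; see Rudin \cite{Ru90} and \cite{Pe}. Such a space must be a \emph{Dowker space}, that is, normal and not countably paracompact. We know of no published example, under any set-theoretic hypothesis.

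We prove two results. The first holds in ZFC and misses linear Lindel\"ofness at a single cardinal: there is a Dowker space which is $H$-compact for the class of all uncountable regular cardinals other than $\aleph_2$ (Theorem \ref{dowker}). In particular it has countable extent. Dowker spaces with countable extent were known under additional axioms, for example CH \cite{JKR}. We know of no earlier one in ZFC. The ZFC Dowker spaces closest to ours are those of Rudin \cite{Ru71}, of Kojman and Shelah \cite{KS}, and especially the recent locally Lindel\"of $P$-space of cardinality $\aleph_2$ of Carvalho and Rodrigues \cite{CR}. As in \cite{CR}, we arrange levels over $\omega_2$ in the manner of de Caux \cite{dC} and use Todorcevic's walks \cite{To}. The new point is that levels are made to merge. This removes any need for guessing or oscillation, and the whole proof takes about a page.

The second result removes the exception. If some $\kappa=\aleph_{\alpha+\omega}$ is a strong limit and $2^\kappa=\kappa^+$, then there is a normal linearly Lindel\"of space which is not Lindel\"of (Theorem \ref{main}). No square, diamond or approachability principle is assumed. Thus the theorem applies to every model of GCH, whatever reflection principles it satisfies, and the opposite answer cannot be obtained by set forcing over such a model (Corollary \ref{gch}). We do not obtain this second example in ZFC.

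The second space consists of subalgebras of $\kappa$, and so is a relative of the Buzyakova--Gryzlov space of small subsets of $\aleph_\omega$ described in \cite{AB}. Normality comes from a closing-off argument of the kind used in \cite{Ru71,KS}. We also use an argument of Solovay \cite{So} on $\omega$-closed sets, and Shelah's analysis of elementary submodels by means of exact upper bounds \cite{Sh}. The main work is to show that the space becomes Lindel\"of when one point is added (Theorem \ref{lind}). This is done by a category argument in a countable tree of filters. Its last step is the classical fact that a Borel well-founded relation has countable rank.

\section{Preliminaries}\label{prel}

Spaces are Hausdorff and filters are proper. For regular $\nu$, a space is \emph{$[\nu,\nu]$-compact} if every subset $A$ of cardinality $\nu$ has a \emph{complete accumulation point}, that is, a point each neighborhood of which meets $A$ in $\nu$ points. A space is Lindel\"of if and only if every countably complete filter on it has a cluster point. Lindel\"of spaces are $[\nu,\nu]$-compact for all uncountable regular $\nu$, and regular Lindel\"of spaces are normal. A \emph{$P$-space} is a space in which $G_\delta$ sets are open.

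By \cite{Do}, a normal space is countably paracompact if and only if, for every decreasing sequence $(E_n)_{n<\omega}$ of closed sets with empty intersection, there are open sets $G_n\supseteq E_n$ with empty intersection.

For ordinal-valued functions on $\omega$, we write $f<^*g$ if $f(n)<g(n)$ for almost all (that is, all but finitely many) $n$. The relations $\le^*$ and $=^*$ are defined likewise. An upper bound $f$ of a $<^*$-increasing sequence $(f_\rho)_{\rho<\gamma}$ of limit length is \emph{exact} if each $g<^*f$ satisfies $g<^*f_\rho$ for some $\rho<\gamma$. An exact upper bound is $\le^*$ every other upper bound. We use the following known facts.

\smallskip
(F1) If $\cf\gamma>2^{\omega}$, then every $<^*$-increasing sequence of length $\gamma$ has an exact upper bound (\cite{Sh}; \cite[Lemma 24.10]{Je}).

(F2) If $f$ is an exact upper bound of $(f_\rho)_{\rho<\gamma}$, then $\cf f(n)\le\cf\gamma$ for almost all $n$. Otherwise, on the infinite set of exceptions take the pointwise supremum of the values below $f(n)$ along a cofinal subsequence of length $\cf\gamma$, and elsewhere take $0$. This function contradicts exactness.

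(F3) A well-founded Borel relation on $\omega^\omega$ has countable rank \cite[Theorem 31.1]{Ke}.

\section{A Dowker space with countable extent}\label{zfc}

This section uses ZFC only. Split $S=\{\delta<\omega_2\mid\cf\delta=\omega_1\}$ into stationary sets $S_N$, $N<\omega$. Define $h:\omega_2\to\omega$ to be $N$ on $S_N$ and $0$ outside $S$. Put $L_{\beta+1}=\{\beta\}$, and for limit $\beta$ let $L_\beta$ be cofinal in $\beta$ of order type $\cf\beta$. For $\alpha\le\beta<\omega_2$, let $w(\alpha,\beta)$ be the largest value of $h$ along the walk from $\beta$ to $\alpha$. That is,
\[
w(\alpha,\alpha)=h(\alpha),\qquad
w(\alpha,\beta)=\max\{h(\beta),\,w(\alpha,\min(L_\beta\setminus\alpha))\}\quad(\alpha<\beta).
\]
In particular, $w(\alpha,\beta)\ge h(\beta)$.

\begin{lemma}\label{walk}
If $\delta\in S$ and $\delta\le\beta<\omega_2$, then there is $\eta<\delta$ such that
$w(\alpha,\beta)=\max\{w(\alpha,\delta),w(\delta,\beta)\}$ whenever $\eta<\alpha\le\delta$.
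\end{lemma}

\begin{proof}
We use induction on $\beta$, the case $\beta=\delta$ being clear. If $\beta>\delta$, then $L_\beta\cap\delta$ is countable, hence bounded in $\delta$. For $\alpha\le\delta$ above such a bound, $\min(L_\beta\setminus\alpha)$ equals $\beta'=\min(L_\beta\setminus\delta)$. Since $\delta\le\beta'<\beta$, the inductive hypothesis applies to $\beta'$.
\end{proof}

Let $Z=\{(\alpha,m)\in\omega_2\times\omega\mid m\ge h(\alpha)\}$ and $Z_\beta=\{(\alpha,m)\in Z\mid\alpha\le\beta\}$. We call $m$ the \emph{level} of $(\alpha,m)$. A subset of $Z$ is \emph{bounded} if it is contained in some $Z_\beta$. Define $\pi_\beta:Z_\beta\to\omega$ by
\[
\pi_\beta(\alpha,m)=\max\{m,w(\alpha,\beta)\}.
\]
Then $\pi_\beta(\beta,m)=m$, and $(\beta,n)\in Z$ for every value $n$ of $\pi_\beta$. The points $(\alpha,m)$ with $\alpha\notin S$ are declared isolated. For $\delta\in S$, the basic neighborhoods of $(\delta,n)\in Z$ are the sets
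\[
U_\eta(\delta,n)=\{(\alpha,m)\in Z\mid \eta<\alpha\le\delta,\ \pi_\delta(\alpha,m)=n\}\qquad(\eta<\delta).
\]
By Lemma \ref{walk}, if $\delta\le\beta$ and $\eta$ is large enough, then $\pi_\beta$ is constant on $U_\eta(\delta,n)$, with value $\max\{n,w(\delta,\beta)\}$. It follows that these neighborhoods are open, that each $Z_\beta$ is clopen, and that each $\pi_\beta$ is continuous.

\begin{theorem}\label{dowker}
The following statements hold.
\begin{enumerate}
\item $Z$ is a zero-dimensional Hausdorff $P$-space of cardinality $\aleph_2$.
\item Each $Z_\beta$ is Lindel\"of.
\item If $F,F'$ are closed and unbounded, then $F\cap F'$ contains points of arbitrarily high level.
\item $Z$ is a Dowker space.
\item $Z$ is $[\nu,\nu]$-compact for every uncountable regular $\nu\ne\aleph_2$. In particular, $Z$ has no uncountable closed discrete subset.
\end{enumerate}
\end{theorem}

\begin{proof}
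(1) The sets $Z_\beta$ and the fibers of the maps $\pi_\beta$ are clopen and separate points. Each $U_\eta(\delta,n)$ is a Boolean combination of such sets. Finally, $Z$ is a $P$-space because $\cf\delta=\omega_1$ for $\delta\in S$.

(2) We use induction on $\beta$. If $\beta\notin S$, then $Z_\beta$ is the union of a countable set and of countably many earlier $Z_\alpha$'s. Let $\beta\in S$, and consider an open cover of $Z_\beta$. For each $n\ge h(\beta)$, some member of the cover contains a set $U_{\eta_n}(\beta,n)$. These countably many members cover $Z_\beta\setminus Z_\eta$, where $\eta=\sup_n\eta_n<\beta$. The rest, $Z_\eta$, is Lindel\"of.

(3) Suppose that $\delta\in S$ and that $F$ has points with first coordinates cofinal in $\delta$. Since $\cf\delta=\omega_1$, the map $\pi_\delta$ takes some value $k$ on cofinally many of these points, and so $(\delta,k)\in F$. The same applies to $F'$. Hence, for all $\delta\in S$ in some club, both $F$ and $F'$ have a point with first coordinate $\delta$. Thus there are $n,n'$ and an unbounded $A\subseteq\omega_2$ such that $(\alpha,n)\in F$ and $(\alpha,n')\in F'$ for all $\alpha\in A$.

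Let $N\ge\max\{n,n'\}$ be arbitrary, and let $\delta\in S_N$ be a limit point of $A$. For $\alpha\in A\cap\delta$ we have $w(\alpha,\delta)\ge N$, so
\[
\pi_\delta(\alpha,n)=w(\alpha,\delta)=\pi_\delta(\alpha,n').
\]
Some $k\ge N$ is the common value for cofinally many $\alpha\in A\cap\delta$. Then $(\delta,k)\in F\cap F'$.

(4) By (3), one of any two disjoint closed sets lies in some $Z_\beta$. This subspace is clopen, and it is normal by (1) and (2). So $Z$ is normal.

Let $E_n$ be the set of points of level $\ge n$. It is closed, since $U_\eta(\delta,k)$ contains only points of level $\le k$. The $E_n$ decrease and have empty intersection. If $G_n\supseteq E_n$ is open, then $Z\setminus G_n$ is bounded, by (3) applied with $F=F'=Z\setminus G_n$. A countable union of bounded sets is bounded, so $\bigcap_nG_n\ne\emptyset$.

(5) A set of cardinality $\aleph_1$ lies in some $Z_\beta$, which is Lindel\"of. There is no subset of cardinality $>\aleph_2$.
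\end{proof}

\section{Saturated subsets of a singular cardinal}\label{sat}

In Sections \ref{sat}--\ref{secmain} we assume:
\begin{equation}\tag{$*$}
\kappa=\aleph_{\alpha_0+\omega}\text{ is a strong limit, and }2^\kappa=\kappa^+.
\end{equation}
Put $\lambda=\kappa^+$, $\theta=2^{\aleph_{\alpha_0}}$ and $\kappa_n=\theta^{+n}$. Then $\sup_n\kappa_n=\kappa$, and $\kappa_n^\omega=\kappa_n$ for all $n$ by Hausdorff's formula.

Fix a large regular $\chi$ and a well-ordering $\lhd$ of $H(\chi)$. Let $\Sk(u)$ be the set of elements definable in $(H(\chi),\in,\lhd,\theta)$ with parameters from $u$. It is an elementary submodel. For $\alpha<\kappa$, let $e_\alpha$ be the $\lhd$-least bijection from $\alpha$ onto $|\alpha|$.

Every family of at most $\kappa$ members of $\prod_n\kappa_{n+1}$ has a $<^*$-bound in that product. By (F1), there is therefore a $<^*$-increasing sequence $(f_\gamma)_{\gamma<\lambda}$ in the product such that $f_\gamma$ is an exact upper bound of its predecessors whenever $\cf\gamma>\theta$. We take the $\lhd$-least such sequence.

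Call $y\subseteq\kappa$ \emph{saturated} if
\begin{itemize}
\item $\theta\subseteq y$ and $\Sk(y)\cap\kappa=y$;
\item $\sup a\in y$ for every countable $a\subseteq y$ which is bounded in $\kappa$.
\end{itemize}
Intersections of saturated sets are saturated. Since $\kappa_n^\omega=\kappa_n$, every subset of $\kappa$ of cardinality $\le\kappa_n$ lies in a saturated set of cardinality $\kappa_n$. The latter can also be taken closed under countably many given operations from countable subsets of $\kappa$ to $\kappa$.

For $\gamma<\lambda$ and saturated $y$, put
\[
b_\gamma=\Sk(\{\gamma\})\cap\kappa,\qquad y^*=\{\gamma<\lambda\mid b_\gamma\subseteq y\}.
\]
Each $b_\gamma$ is countable.

\begin{proposition}\label{basic}
The following statements hold, where $x$ and $y$ range over saturated sets.
\begin{enumerate}
\item If $\xi<\alpha\in y$, then $\xi\in y$ if and only if $e_\alpha(\xi)\in y$.
\item If $x\subseteq y$ and $\sup(x\cap\kappa_m)=\sup(y\cap\kappa_m)$ for all $m\le n$, then $x\cap\kappa_n=y\cap\kappa_n$. Hence, for fixed $n$, there is no infinite strictly decreasing sequence of sets of the form $y\cap\kappa_n$.
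\item If $y\ne\kappa$, then $y\cap\kappa_n$ is bounded in $\kappa_n$ for almost all $n$.
\item Every countable subset of $y$ which is bounded in $\kappa$ belongs to $\Sk(y)$.
\item Every countable subset of $\kappa$ is contained in some $b_\gamma$.
\item If $\gamma\in y^*$ and $M=\Sk(y\cup\{\gamma\})$, then $M\cap\kappa=y$ and $M\cap\lambda\subseteq y^*$.
\item If $\rho<\gamma<\lambda$, there is a bounded subset $d$ of $\kappa$ such that, for every $y$ with $\gamma\in y^*$, we have $\rho\in y^*$ if and only if $d\subseteq y$.
\item If $\gamma\in y^*$ and $y^*\cap\gamma\subseteq\delta<\gamma$, then $f_\gamma(n)=\min(y\setminus f_\delta(n))$ for almost all $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Each of $\xi$ and $e_\alpha(\xi)$ is definable from the other and $\alpha$.

(2) We show by induction on $m\le n$ that $x\cap\kappa_m=y\cap\kappa_m$. For $m=0$ both sets equal $\theta$. Let $\xi\in y\cap\kappa_{m+1}$. As $\xi+1\in y$, there is $\alpha\in x$ with $\xi<\alpha<\kappa_{m+1}$. Then $e_\alpha(\xi)\in y\cap\kappa_m=x\cap\kappa_m$, so $\xi\in x$ by (1). For the last assertion, intersect the first terms of the sequence to get decreasing saturated sets. Their finitely many suprema are eventually constant.

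(3) Let $c:\kappa_{n+1}\to\kappa_{n+1}$ be the $\lhd$-least function which takes each value on a stationary set of ordinals of cofinality $\omega$. If $y\cap\kappa_{n+1}$ is unbounded, then it meets each of these stationary sets, being closed under countable suprema. As $y$ is closed under $c$, we get $\kappa_{n+1}\subseteq y$. If this happens for infinitely many $n$, then $y=\kappa$.

(4) We use induction on $n$ for countable $a\subseteq y\cap\kappa_n$. If $n=0$, use $\theta^\omega=\theta\subseteq y$. If $a\subseteq\kappa_{n+1}$, then $\alpha=\sup a+1$ belongs to $y$, and $e_\alpha[a]\subseteq y\cap\kappa_n$. So $e_\alpha[a]$ is in $\Sk(y)$, and hence so is $a$.

(5) By $(*)$, the countable subsets of $\kappa$ have a definable enumeration of length $\lambda$. So each is an element, and hence a subset, of some $\Sk(\{\gamma\})$.

(6) Let $\xi\in M\cap\kappa$ be defined by a formula from $\gamma$ and an $l$-tuple $\bar\eta$ from $y$. Choose $n$ such that $\xi$ and the entries of $\bar\eta$ are below $\kappa_n$. With $\gamma$ fixed, the formula defines a partial function $\Phi$ from $\kappa_n^{\,l}$ to $\kappa_n$, with $\Phi(\bar\eta)=\xi$ and $\Phi\in\Sk(\{\gamma\})\cap H(\kappa)$. Since $\kappa$ is a strong limit, there is a definable bijection from $H(\kappa)$ onto $\kappa$. It sends $\Phi$ to an element of $b_\gamma\subseteq y$. Hence $\Phi\in\Sk(y)$ and $\xi\in y$. Finally, if $\rho\in M\cap\lambda$, then $b_\rho\subseteq M\cap\kappa=y$.

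(7) Let $e$ be the $\lhd$-least surjection from $\kappa$ onto $\gamma$, and choose $\iota$ with $e(\iota)=\rho$. For $\xi\in b_\rho$, choose a function $t_\xi:\lambda\to\kappa$, definable without parameters, with $t_\xi(\rho)=\xi$. Let $d_\xi\le\iota$ be least such that $t_\xi(e(d_\xi))=\xi$. Each of $\xi$ and $d_\xi$ is definable from the other and $\gamma$. So, by (6), if $\gamma\in y^*$, then $\xi\in y$ if and only if $d_\xi\in y$. Take $d=\{d_\xi\mid\xi\in b_\rho\}$.

(8) Let $M$ be as in (6), so that $M\cap\gamma\subseteq\delta$. Since $\theta\subseteq M$, the ordinal $\gamma$ is a limit and $\nu=\cf\gamma>\theta$. Also $\nu<\kappa$. Thus $f_\gamma$ is an exact upper bound. By (F2), $M$ contains a sequence $(c_n)_{n<\omega}$ such that, for almost all $n$, $c_n$ maps $\nu$ onto a cofinal subset of $f_\gamma(n)$.

Every $f_\gamma(n)$ is in $M\cap\kappa=y$, and $f_\delta<^*f_\gamma$. So, if the conclusion fails, there are an infinite $A\subseteq\omega$ and ordinals $\xi_n\in y$, for $n\in A$, with $f_\delta(n)\le\xi_n<f_\gamma(n)$. We may assume that $c_n$ is as above for all $n\in A$. Let $j_n<\nu$ be least with $c_n(j_n)\ge\xi_n$. Then $j_n\in M\cap\nu\subseteq y$. Through the pairing function on ordinals, $(j_n)_{n\in A}$ is coded by a countable subset of $y\cap\nu$. Hence this sequence belongs to $M$, by (4).

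Put $g(n)=c_n(j_n)$ for $n\in A$ and $g(n)=0$ otherwise. Then $g\in M$ and $g<^*f_\gamma$. By exactness and elementarity, $g<^*f_\rho$ for some $\rho\in M\cap\gamma$. As $\rho<\delta$, we get $g<^*f_\delta$. But $g(n)\ge f_\delta(n)$ for all $n\in A$, a contradiction.
\end{proof}

\section{Cluster points of countably complete filters}\label{filters}

Let $Y$ be the set of all saturated sets. For countable $a\subseteq\kappa$, put $C_a=\{y\in Y\mid a\subseteq y\}$, and write $C_\xi$ for $C_{\{\xi\}}$. Give $Y$ the topology generated by the sets
\[
C_\xi,\quad Y\setminus C_\xi\quad(\xi<\kappa),\qquad\qquad C_{b_\gamma}\quad(\gamma<\lambda).
\]
All of them are clopen, so $Y$ is zero-dimensional and Hausdorff.

In this section, \emph{filter} means countably complete filter on $Y$, and the same applies to extensions of filters. A filter $\mathcal G$ \emph{decides} $\xi$ if it contains $C_\xi$ or $Y\setminus C_\xi$. Put $K(\mathcal G)=\{\xi<\kappa\mid C_\xi\in\mathcal G\}$. For countable $a$, we have $C_a\in\mathcal G$ if and only if $a\subseteq K(\mathcal G)$. It follows that $K(\mathcal G)$ is saturated.

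\begin{lemma}\label{decide}
For every $\beta<\kappa$, each filter has an extension which decides all $\xi<\beta$.
\end{lemma}

\begin{proof}
We use induction on $\beta$. The case $\beta\le\theta$ is trivial. Let $\beta>\theta$, and let $\mu$ be the largest cardinal less than $\beta$. By the inductive hypothesis, we may assume that the given filter $\mathcal F$ decides all $\xi<\mu$. By Proposition \ref{basic}(1),
\begin{equation}\label{dag}
\text{if $\alpha\in K(\mathcal F)$ and $|\alpha|\le\mu$, then $\mathcal F$ decides all $\xi\le\alpha$.}
\end{equation}

Suppose first that there is $\eta<\beta$ such that, for every countable $c\subseteq[\eta,\beta)$, the set $\{x\in Y\mid x\cap c=\emptyset\}$ meets every member of $\mathcal F$. These sets and $\mathcal F$ generate a filter which decides all $\xi\in[\eta,\beta)$. Apply the inductive hypothesis for $\eta$ to this filter.

Otherwise, for every $\eta<\beta$ there is a countable $c(\eta)\subseteq[\eta,\beta)$ such that $\{x\mid x\cap c(\eta)\ne\emptyset\}\in\mathcal F$. We show that $\mathcal F$ already decides every $\xi<\beta$. By \eqref{dag}, it suffices to find $\alpha\in K(\mathcal F)$ with $\alpha\ge\xi$ and $|\alpha|\le\mu$.

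If $\beta=\alpha+1$, then $c(\alpha)=\{\alpha\}$, and $\alpha$ works. If $\cf\beta=\omega$, choose $(\eta_i)_{i<\omega}$ increasing and cofinal in $\beta$, and put $\alpha=\beta$. In this case $\beta$ is not a cardinal, so $|\alpha|=\mu$. If $\cf\beta>\omega$, choose $\eta_0=\xi$ and $\sup c(\eta_i)<\eta_{i+1}<\beta$, and put $\alpha=\sup_i\eta_i<\beta$. In the last two cases, a saturated set which meets every $c(\eta_i)$ has a countable subset with supremum $\alpha$, and so contains $\alpha$. By countable completeness, $\alpha\in K(\mathcal F)$.
\end{proof}

\begin{lemma}\label{split}
For every filter $\mathcal G$ and every $k<\omega$, there are extensions $\mathcal G_i$ of $\mathcal G$, for $i<\omega$, such that
\begin{enumerate}
\item each $\mathcal G_i$ decides all $\xi<\kappa_k$;
\item for every $\xi\in\kappa\setminus K(\mathcal G)$, some $\mathcal G_i$ contains $Y\setminus C_\xi$.
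\end{enumerate}
\end{lemma}

\begin{proof}
Fix $n\ge k$. Consider the sets $\kappa_n\cap K(\mathcal H_1)\cap\dots\cap K(\mathcal H_l)$, where $\mathcal H_1,\dots,\mathcal H_l$ are extensions of $\mathcal G$ deciding all $\xi<\kappa_n$. By Proposition \ref{basic}(2), one of these sets is minimal. If $\xi\in\kappa_n\setminus K(\mathcal G)$, then, by Lemma \ref{decide}, some such extension contains $Y\setminus C_\xi$. So the minimal set omits $\xi$, and one of the finitely many filters defining it contains $Y\setminus C_\xi$. Collect these filters for all $n\ge k$.
\end{proof}

\begin{theorem}\label{lind}
$Y$ is Lindel\"of.
\end{theorem}

\begin{proof}
Let $\mathcal F$ be a filter. We look for a cluster point. Define filters $\mathcal G_s$, for $s\in\omega^{<\omega}$, starting from $\mathcal G_\emptyset=\mathcal F$. The filters $\mathcal G_{s^\frown i}$ are given by Lemma \ref{split} applied to $\mathcal G_s$ with $k=|s|+1$. Write $K_s=K(\mathcal G_s)$. For $r\in\omega^\omega$, put
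\[
y_r=\bigcup_nK_{r\res n},\qquad R_r=\bigcup_nK_{r\res n}^*.
\]
Since $\mathcal G_{r\res n}$ decides all $\xi<\kappa_n$, we have
\begin{equation}\label{trace}
y_r\cap\kappa_n=K_{r\res n}\cap\kappa_n.
\end{equation}
Hence $y_r$ is saturated. Clearly $R_r\subseteq y_r^*$.

If $R_r=y_r^*$ for some $r$, then every subbasic neighborhood of $y_r$ belongs to some $\mathcal G_{r\res n}$. These filters increase and extend $\mathcal F$, so $y_r$ is a cluster point of $\mathcal F$. Suppose, towards a contradiction, that there is no such $r$. Then $\omega^\omega$ is covered by the sets
\[
D_\gamma=\{r\in\omega^\omega\mid\gamma\in y_r^*\setminus R_r\}\qquad(\gamma<\lambda).
\]

Each $D_\gamma$ is closed, by \eqref{trace}. It is also nowhere dense. Indeed, let $r\in D_\gamma$ and $s=r\res n$. There is $\xi\in b_\gamma\setminus K_s$, and some $\mathcal G_{s^\frown i}$ contains $Y\setminus C_\xi$. No extension of $s^\frown i$ belongs to $D_\gamma$. By the Baire category theorem, it now suffices to show that countably many of the $D_\gamma$ cover $\omega^\omega$.

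We claim that $R_r$ is an initial segment of $y_r^*$. Let $\rho<\gamma$, with $\rho\in y_r^*$ and $\gamma\in R_r$, and take $d$ as in Proposition \ref{basic}(7). Then $d\subseteq y_r$. As $d$ is bounded, \eqref{trace} gives an $n$ with $d\cup b_\gamma\subseteq K_{r\res n}$. Applying \ref{basic}(7) to the saturated set $K_{r\res n}$, we get $\rho\in R_r$.

Put $\gamma_r=\min(y_r^*\setminus R_r)$ and $\delta_r=\sup\{\rho+1\mid\rho\in R_r\}$. By the claim,
\begin{equation}\label{gap}
y_r^*\cap\gamma_r=R_r\subseteq\delta_r\le\gamma_r.
\end{equation}
Moreover $\delta_r=\sup_n\delta_{r\res n}$, where $\delta_s=\sup\{\rho+1\mid\rho\in K_s^*\}$. The closure of a countable set of ordinals is countable, so $\Delta=\{\delta_r\mid r\in\omega^\omega\}$ is countable. Each set $\{r\mid\delta_r\le\delta\}$ is closed. Hence, for $\delta\in\Delta$, the set
\[
B_\delta=\{r\mid\delta_r=\delta\}\setminus D_\delta
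\]
is Borel.

Fix $\delta\in\Delta$, and put $g_r(n)=\min(y_r\setminus f_\delta(n))$. Since $f_\delta(n)<\kappa_{n+1}\in y_r$, by \eqref{trace} this value depends only on $r\res(n+1)$. So the relation $g_r<^*g_{r'}$ is Borel. If $r\in B_\delta$, then $\gamma_r\ne\delta$. Thus $g_r=^*f_{\gamma_r}$, by \eqref{gap} and Proposition \ref{basic}(8). Therefore, for $r,r'\in B_\delta$,
\[
g_r<^*g_{r'}\quad\text{if and only if}\quad\gamma_r<\gamma_{r'}.
\]
So this Borel relation on $B_\delta$ is well-founded. By (F3), the set $\Gamma_\delta=\{\gamma_r\mid r\in B_\delta\}$ is countable.

Every $r$ belongs either to $D_{\delta_r}$ or to $B_{\delta_r}$, and in the latter case it belongs to $D_\gamma$ for some $\gamma\in\Gamma_{\delta_r}$. Hence the $D_\gamma$ with $\gamma\in\Delta\cup\bigcup_{\delta\in\Delta}\Gamma_\delta$ form a countable cover of $\omega^\omega$. This is the desired contradiction.
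\end{proof}

\section{The case of linear Lindel\"ofness}\label{secmain}

The set $\kappa$ is itself a point of $Y$. Let $X=Y\setminus\{\kappa\}$.

\begin{theorem}\label{main}
Assume $(*)$. Then $X$ is a zero-dimensional Hausdorff space with the following properties.
\begin{enumerate}
\item $X$ is not Lindel\"of. In fact, it has an open cover with no subcover of cardinality $<\kappa$.
\item $X$ is linearly Lindel\"of.
\item $X$ is normal.
\end{enumerate}
\end{theorem}

\begin{proof}
For $x\in X$, put $\sigma_x(n)=\sup(x\cap\kappa_n)$. As $x$ is closed under successors, $x\cap\kappa_n\subseteq\sigma_x(n)$ for $n\ge1$. Let $X_k$ be the set of those $x\in X$ with $\sigma_x(n)<\kappa_n$ for all $n>k$. The $X_k$ increase, and they cover $X$ by Proposition \ref{basic}(3).

(1) The sets $Y\setminus C_\xi$, for $\xi<\kappa$, form an open cover of $X$. Any fewer than $\kappa$ ordinals lie in a saturated set of cardinality $<\kappa$, and this point of $X$ is not covered by the corresponding sets.

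(2) Let $A\subseteq X$ have uncountable regular cardinality $\nu$. We claim that $\nu$ members of $A$ omit the same ordinal $\xi<\kappa$. If $\nu>\kappa$, this is the pigeonhole principle. If $\nu<\kappa$, choose $k$ with $\kappa_k\ge\nu$ and $|A\cap X_k|=\nu$, and let
\[
\xi=\sup\{\sigma_x(k+1)\mid x\in A\cap X_k\}<\kappa_{k+1}.
\]
This proves the claim. The set $Y\setminus C_\xi$ is contained in $X$, and it is Lindel\"of by Theorem \ref{lind}. So it contains a complete accumulation point of $A$.

(3) Let $F,F'$ be disjoint closed subsets of $X$. The space $Y$ is regular and Lindel\"of, hence normal. So it suffices to show that the point $\kappa$ is not in the closure of both sets. Suppose that it is.

By Proposition \ref{basic}(5), every $C_a$ is a neighborhood of $\kappa$, so it meets $F$ and $F'$. There is a $k$ such that every $C_a$ meets both $F\cap X_k$ and $F'\cap X_k$. Otherwise, choose a counterexample $a_k$ for each $k$, and consider $a=\bigcup_ka_k$. For countable $a\subseteq\kappa$, pick
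\[
x_a\in F\cap X_k\cap C_a,\qquad x'_a\in F'\cap X_k\cap C_a.
\]
Choose a saturated set $z\supseteq\kappa_k$ of cardinality $\kappa_k$ which contains $\sigma_{x_a}(n)$ and $\sigma_{x'_a}(n)$ for all countable $a\subseteq z$ and all $n>k$. Then $z\in X$.

The sets $\{x_{a'}\mid a\subseteq a'\subseteq z,\ a'\text{ countable}\}$, for countable $a\subseteq z$, generate a countably complete filter. Let $y\in Y$ be a cluster point of it. For $\xi\in z$, the closed set $C_\xi$ belongs to this filter, so $z\subseteq y$. If $n>k$ and $\sigma_z(n)\le\xi<\kappa_n$, then all $x_a$ with $a\subseteq z$ lie in the closed set $Y\setminus C_\xi$, so $\xi\notin y$. Thus $\sup(y\cap\kappa_n)=\sup(z\cap\kappa_n)$ for $n>k$. The same holds for $n\le k$, as $\kappa_k\subseteq z$. By Proposition \ref{basic}(2), $y=z$.

Hence $z$ is in the closure of $F$, and so $z\in F$. The same argument with the points $x'_a$ gives $z\in F'$, a contradiction.
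\end{proof}

\section{Consequences for models of set theory and for $H$-compactness}\label{conseq}

\begin{corollary}\label{gch}
There is a normal linearly Lindel\"of space which is not Lindel\"of in each of the following cases.
\begin{enumerate}
\item $\aleph_\omega$ is a strong limit and $2^{\aleph_\omega}=\aleph_{\omega+1}$; in particular, GCH holds.
\item The universe is a set forcing extension of a model of GCH.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (1), $(*)$ holds with $\alpha_0=0$. In case (2), GCH still holds above the cardinality of the forcing, so $(*)$ holds for every sufficiently large $\alpha_0$. Apply Theorem \ref{main}.
\end{proof}

A GO space is normal and countably paracompact, whether or not it is $H$-compact. For normal spaces in general, $H$-compactness gives countable paracompactness only for the trivial reason.

\begin{corollary}\label{class}
Let $H$ be a class of infinite regular cardinals. Suppose that either $\aleph_2\notin H$, or $(*)$ holds for some $\alpha_0$. Then the following conditions are equivalent.
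\begin{enumerate}
\item Every normal $H$-compact space is countably paracompact.
\item $\omega\in H$.
\end{enumerate}
\end{corollary}

\begin{proof}
(2) $\Rightarrow$ (1) holds because countably compact spaces are countably paracompact.

(1) $\Rightarrow$ (2) Suppose that $\omega\notin H$. If $\aleph_2\notin H$, then the space $Z$ of Theorem \ref{dowker} is a counterexample to (1). Under $(*)$, so is the space $X$ of Theorem \ref{main}, since a countably paracompact linearly Lindel\"of space is Lindel\"of \cite{Mi,Ho}.
\end{proof}

\begin{remark}
The hypothesis $(*)$ enters in two ways. The equality $2^\kappa=\kappa^+$ gives Proposition \ref{basic}(5). The assumption that $\kappa$ is a strong limit gives \ref{basic}(6), on which \ref{basic}(7) and (8) depend, as well as the choice of $\theta$ below $\kappa$. We do not know whether the conclusion of Theorem \ref{main} is provable in ZFC. By Corollary \ref{gch}, in a model where it fails, GCH must fail at a proper class of cardinals.
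\end{remark}

\end{document}
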